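\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[british]{babel}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcounter{stepctr}
\newcommand{\step}[1]{\par\bigskip\refstepcounter{stepctr}%
\noindent\textbf{Step \thestepctr:} #1.\par}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\om}{\omega}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}
\title{A note on Marstrand's theorem for fractal sets of directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Marstrand's projection theorem holds for almost every direction with respect to any uniformly perfect measure, for instance the Cantor measure. This settles a problem of Keleti and Shmerkin.
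\end{abstract}
\maketitle

\section{Introduction}
Our main result replaces Lebesgue measure in Marstrand's projection theorem by measures whose dimension may be arbitrarily small.

\begin{theorem}\label{thm.main}
Let $n\geq1$, and let $\gamma:[0,1]\to\R^{n+1}$ be a $C^{n+1}$ curve for which $\det(\gamma,\gamma',\ldots,\gamma^{(n)})$ never vanishes. Put $\pi_t(z)=z\cdot\gamma(t)$.

Let $\om$ be a uniformly perfect probability measure on $[0,1]$, and let $E\subset\R^{n+1}$ be a Borel set. Then, for $\om$-almost every $t$,
\[
\dim\pi_t(E)=\min\{\dim E,1\},
\]
and $\pi_t(E)$ has positive Lebesgue measure if $\dim E>1$.
\end{theorem}

We write $\dim$ for Hausdorff dimension. A finite Borel measure $\om$ on $\R$ is \emph{$D$-perfect} if
\begin{equation}\label{eq.perfect}
\om(B(x,r))\leq\tfrac12\,\om(B(x,Dr))\qquad\text{for all }x\in\R\text{ and }0<r\leq 1/D,
\end{equation}
and \emph{uniformly perfect} if this holds for some $D\geq2$. Ahlfors regular measures of positive dimension are examples, as are non-atomic self-similar measures.

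The principal case is $n=1$, which includes the orthogonal projections of the plane. For Lebesgue measure it is Marstrand's theorem \cite{Mar}. If $\om$ is Ahlfors regular of dimension $\kappa<1$, the estimates of Kaufman \cite{Kau} and Falconer \cite{Fal} give the conclusion when $\dim E\leq\kappa$ or $\dim E>2-\kappa$. Between these values, the best earlier bound we know of is $\dim\pi_t(E)\geq(\dim E+\kappa)/2$, proved by Ren and Wang \cite{RW} after work of Bourgain \cite{Bou10} and of Orponen and Shmerkin \cite{OS}. Dimension alone is not enough: by examples of Kaufman and Mattila \cite{KM}, for every $\kappa<1$ the theorem fails for some measure satisfying $\om(B(x,r))\lesssim r^\kappa$. Regularity of $E$ is known to prevent a drop in dimension, see \cite{Hoc14,Shm,Orp,Wu}. Whether regularity of $\om$ does so appears to have been open, even for the middle-third Cantor measure.

For $n\geq2$ and Lebesgue measure, Theorem \ref{thm.main} is the restricted projection theorem onto lines, see \cite{KOV,PYZ,Har,GGW}. That case is not new, although the proof below needs neither decoupling nor tangency bounds.

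Keleti and Shmerkin asked how small a subset of the line can be if it contains a scaled copy of the Cantor set $K$ at every point. Hochman \cite{Hoc17} recorded the problem and obtained the lower bound $\dim K+c$ for some $c>0$. If the copies are centred at all points of $\R$, then \cite{RW} gives $(1+\dim K)/2$. We obtain full dimension, whether the centres range over $\R$ or only over the set itself.

\begin{corollary}\label{cor.copies}
Let $K$ be a translate of the middle-third Cantor set, and let $X,Y\subset\R$ be non-empty. Suppose that for every $x\in X$ there is $r\neq0$ with $x+rK\subset Y$. Then $\dim Y=1$ or $\dim Y>\dim X$. In particular, $\dim Y=1$ if $X=\R$ or $X=Y$.
\end{corollary}

Fiedler and Stull \cite{FS} call a set of directions \emph{universal} for a class of sets if each set in the class has a projection of maximal dimension in one of those directions. They found a universal set of dimension zero for Ahlfors regular sets. We find one for all Borel sets.

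\begin{corollary}\label{cor.zero}
For each $\gamma$ as above there is a probability measure $\om$ on $[0,1]$, with support of box dimension zero, for which the conclusion of Theorem \ref{thm.main} holds for every Borel set $E$.
\end{corollary}

The strategy comes from O'Regan's proof of the asymmetric discretised ring theorem \cite{OR}, which follows Bourgain \cite{Bou05}. There one builds a sum of $m$ products, extracts a tiny Fourier decay exponent $\tau$ from each multiplicative convolution, and takes $m$ so large that $m\tau$ beats the competing exponent. In our setting a heavy tube supplies such a sum. Each angular scale at which the tube branches contributes the product of a displacement along the tube and a small change of direction. These products are not independent, so we collect their gains one at a time by an $L^2$ inequality. The factorisation of the mass of a tube over intermediate scales has precedents in \cite{OS,Orp}, and the use of $L^1$ estimates after splitting a measure into good and bad parts in \cite{GIOW,Har}.

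\section{Preliminary definitions and results}
\subsection*{Notation and uniform perfectness}
Balls are closed, $3I$ is the concentric triple of an interval $I$, and $a_+=\max\{a,0\}$. We use $\lesssim$, $\sim$ and $O(\,\cdot\,)$ for bounds up to constants, which never depend on the small scales $\de$ and $\De$. We put $e(x)=e^{2\pi ix}$ and $\widehat\nu(\xi)=\int e(-\xi x)\,d\nu(x)$. The $N$-fold additive convolution of $\nu$ is $\nu^{*N}$.

Call a $D$-perfect measure \emph{normalised} if $\om([-1,2])\leq1$. Iterating \eqref{eq.perfect} shows that $D$-perfect measures have no atoms, and that normalised ones satisfy
\begin{equation}\label{eq.frostman}
\om(B(x,r))\leq2r^\kappa\quad\text{for }x\in[0,1],\ 0<r\leq1,\qquad\text{where }\kappa=\frac{\log2}{\log D}.
\end{equation}
If $I$ has length at most $1$ and $\om(3I)>0$, let $\om^I$ be the image of $\om/\om(3I)$ under the increasing affine map sending the endpoints of $I$ to $0$ and $1$. When $\om$ is $D$-perfect, $\om^I$ is $D$-perfect and normalised.

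An \emph{$s$-Frostman measure} is a measure $\mu$ on the unit ball of $\R^{n+1}$, of mass at most $1$, with $\mu(B(z,r))\leq r^s$ for all $z$ and $r$.

\subsection*{Jets}
We identify $z\in\R^{n+1}$ with the function $z(t)=\pi_t(z)$. For $t\in[0,1]$ and $0<h\leq1$, define the norm
\[
\|z\|_{t,h}=\max_{0\leq k\leq n}h^k|z^{(k)}(t)|.
\]
The hypothesis on $\gamma$ says that $\|z\|_{t,1}\sim|z|$. Hence
\begin{equation}\label{eq.jet1}
h^n|z|\lesssim\|z\|_{t,h}\lesssim|z(t)|+h|z|.
\end{equation}
Since $|z^{(n+1)}|\lesssim|z|$, Taylor's theorem and \eqref{eq.jet1} give
\begin{equation}\label{eq.jet2}
\|z\|_{t',h}\sim\|z\|_{t,h}\qquad\text{if }|t-t'|\leq h.
\end{equation}
Finally, it is clear that
\begin{equation}\label{eq.jet3}
\|z\|_{t,h'}\leq\|z\|_{t,h}\leq(h/h')^n\|z\|_{t,h'}\qquad\text{if }h'\leq h.
\end{equation}

\subsection*{Iterated sums}
Convolution powers of uniformly perfect measures have dimension tending to $1$, see \cite{RS,Kha}. We need a local and uniform version, which we prove by a central limit type estimate at each scale, in the spirit of \cite{Hoc14}.

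\begin{lemma}\label{lem.sums}
Let $D\geq2$ and $0<\eta<1$. There is $N=N(D,\eta)$ such that, if $\om$ is a normalised $D$-perfect measure and $\sigma=\om|_{[0,1]}$, then
\[
\sigma^{*N}(B(x,r))\lesssim r^{1-\eta}\qquad\text{for all }x\in\R\text{ and }r>0.
\]
The implicit constant depends only on $D$ and $\eta$.
\end{lemma}
\begin{proof}
Let $N\geq32$ and $\Lambda=6D\sqrt N$. Write $U_r=[-Dr,1+Dr]$ and $\Sigma=t_1+\cdots+t_N$, and set
\[
q(r)=\sup_x\ \om^N\{(t_j)\in U_r^N:|\Sigma-x|\leq r\}.
\]
Then $q(r)\leq1$ for $r\leq1/D$. We show that
\begin{equation}\label{eq.recursion}
q(r)\leq C\sqrt{(\log N)/N}\;q(\Lambda r)\qquad\text{if }\Lambda r\leq1/D,
\end{equation}
with $C$ absolute. For large $N$ the factor on the right is at most $\Lambda^{\eta-1}$, and the lemma follows by iteration.

Given $t$, choose a uniformly random translate of a grid of mesh $4Dr$. Then sample $t'$ from the normalised restriction of $\om$ to the cell containing $t$. If $t$ is distributed according to $\om$, this defines a symmetric measure $\Pi$ on pairs $(t,t')$, with marginals $\om$, under which $|t-t'|\leq4Dr$. The cell contains $B(t,Dr)$ with probability $1/2$. So, by \eqref{eq.perfect}, conditionally on $t$ we have $|t-t'|>r$ with probability at least $1/4$.

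Consider $N$ pairs $(t_j,t_j')$ under $\Pi^N$. Let $G$ be the event that $|t_j-t_j'|>r$ for at least $N/8$ indices, and $H$ the event that every pair meets $U_r$. By Chebyshev's inequality, $G$ has conditional probability at least $1/2$ given $(t_j)$. Therefore
\begin{equation}\label{eq.coupled}
\om^N\{(t_j)\in U_r^N:|\Sigma-x|\leq r\}\leq2\,\Pi^N(G\cap H\cap\{|\Sigma-x|\leq r\}).
\end{equation}
Now condition on the unordered pairs, which determine $G$ and $H$. We have $\Sigma=c+\sum_j\pm d_j$ with independent uniform signs, where $c$ is the sum of the midpoints and $d_j=|t_j-t_j'|/2$. The variance is at most $v^2$, where $v=2Dr\sqrt N$.

On $G$, the event $|\Sigma-x|\leq r$ has conditional probability $O(N^{-1/2})$, by the Littlewood--Offord inequality of Erd\H{o}s \cite{Erd}. If $c-x\in[kv,(k+1)v)$ with $k\in\mathbb Z$, then it also has conditional probability at most $2\exp(-(|k|-2)_+^2/2)$, by Hoeffding's inequality. The minimum of these two bounds, summed over $k$, is $O(\sqrt{(\log N)/N})$.

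Lastly, $|\Sigma-c|\leq2v$ with conditional probability at least $3/4$, and on $H$ all the $t_j$ lie in $U_{\Lambda r}$. Since $3v=\Lambda r$, it follows that $\Pi^N(H\cap\{c\in V\})\leq2q(\Lambda r)$ for every interval $V$ of length $v$. Inserting these bounds in \eqref{eq.coupled} proves \eqref{eq.recursion}.
\end{proof}

\subsection*{Fourier decay}
The next lemma is Bourgain's estimate for a multiplicative convolution of two measures, see \cite{Bou10} and \cite[Section 2]{OdSS}, applied to an iterated sum.

\begin{lemma}\label{lem.two}
Let $\eta,N,\sigma$ be as in Lemma \ref{lem.sums}. Let $R\geq1$, let $\nu$ be a measure on $[-R,R]$ of mass at most $1$, and put $\theta=(\nu\times\nu)\{|a-a'|\leq1\}$. Then
\[
\int|\widehat\sigma(a)|\,d\nu(a)\lesssim(R^\eta\theta)^{1/(2N)}.
\]
\end{lemma}
\begin{proof}
If $\beta$ is a complex measure with $|\beta|\lesssim\sigma^{*N}$, then Lemma \ref{lem.sums} gives
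\[
\int_{-3R}^{3R}|\widehat\beta|^2\lesssim\int e^{-\pi a^2/R^2}|\widehat\beta(a)|^2\,da
\leq R\iint e^{-\pi R^2(x-y)^2}\,d|\beta|(x)\,d|\beta|(y)\lesssim R^\eta.
\]
Both $g=\widehat\sigma^{\,N}$ and $g'$ are Fourier transforms of such measures. On each interval $[k,k+1]$ we have $\sup|g|^2\lesssim\int_k^{k+1}(|g|^2+|g'|^2)$. By Cauchy--Schwarz,
\[
\int|g|\,d\nu\lesssim\Big(\sum_{k\in\mathbb Z}\nu([k,k+1))^2\Big)^{1/2}R^{\eta/2}\leq(R^\eta\theta)^{1/2}.
\]
Now apply Jensen's inequality.
\end{proof}

For $n\geq2$ we need polynomial phases. We reach them by linearising, as in \cite{BKS}. For a real polynomial $Q$ of degree at most $n$, write $[Q]=\max_{1\leq k\leq n}|Q^{(k)}(0)|$.

\begin{theorem}\label{thm.decay}
Let $D\geq2$ and $0<u<1$. There is $\tau=\tau(n,D,u)\in(0,1)$ with the following property. Let $\om$ be a normalised $D$-perfect measure, let $1/\De$ be a positive integer, and let $\nu$ be a measure of mass at most $1$ on polynomials of degree at most $n$ with $[Q]\lesssim1$. Suppose that
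\[
(\nu\times\nu)\{[Q-\tilde Q]\leq\De^n\}\lesssim\De^u.
\]
Then, whenever $|\lambda|\sim\De^{-4n-1}$,
\[
\int\Big|\int_0^1e(\lambda Q(y))\,d\om(y)\Big|\,d\nu(Q)\lesssim\De^\tau.
\]
The implicit constants in the hypotheses affect the implicit constant in the conclusion, but not $\tau$.
\end{theorem}
\begin{proof}
We may assume that $\De$ is small. Put $u'=\min\{u,\kappa\}$ and $\eta=u'/(4n)$, and let $N=N(D,\eta)$. Divide $[0,1]$ into intervals $J$ of length $\ell=\De^{2n+1}$, with left endpoints $y_J$, and ignore those of measure zero. Let $\sigma_J=\om^J|_{[0,1]}$. Since $|\lambda|\ell^2\sim\De$,
\[
\Big|\int_Je(\lambda Q)\,d\om\Big|\leq\om(3J)\,\big|\widehat{\sigma_J}(\lambda\ell Q'(y_J))\big|+O(\De\,\om(J)).
\]
As $|\lambda|\ell\sim\De^{-2n}$, Lemma \ref{lem.two} bounds the quantity we want by a constant times
\begin{equation}\label{eq.linearised}
\De+\sum_J\om(3J)(\De^{-2n\eta}\theta_J)^{1/(2N)},
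\end{equation}
where $\theta_J=(\nu\times\nu)\{|(Q-\tilde Q)'(y_J)|\lesssim\De^{2n}\}$.

Suppose that $[Q-\tilde Q]>\De^n$. Factorise $p=(Q-\tilde Q)'$ over $\mathbb C$. For $y\in[0,1]$ and $\zeta\in\mathbb C$ we have $|y-\zeta|\gtrsim(1+|\zeta|)\min\{1,|y-\zeta|\}$, and so
\[
|p(y)|\gtrsim\De^n\prod_\zeta\min\{1,|y-\zeta|\},
\]
where $\zeta$ runs over the at most $n-1$ roots of $p$. Hence $|p(y_J)|\lesssim\De^{2n}$ forces $y_J$ to lie within $O(\De)$ of a root. The intervals $3J$ have bounded overlap, so by \eqref{eq.frostman} the sum of $\om(3J)$ over these $J$ is $O(\De^\kappa)$.

It follows that $\sum_J\om(3J)\theta_J\lesssim\De^{u'}$. Since $\sum_J\om(3J)\leq3$, H\"older's inequality bounds \eqref{eq.linearised} by $O(\De^\tau)$ with $\tau=u'/(4N)$.
\end{proof}

\section{Proof of Theorem \ref{thm.main}}
\step{Reduction to a single frequency}
Fix an even, real Schwartz function $\varphi$ whose Fourier transform equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Write $\varphi_\de(x)=\de^{-1}\varphi(x/\de)$ and $\psi_\de=\varphi_\de-\varphi_{2\de}$, so that $\widehat{\psi_\de}$ is supported where $|\xi|\sim1/\de$. We write $\pi_t\mu$ for the image of $\mu$ under $\pi_t$.

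\begin{proposition}\label{prop.single}
Let $D\geq2$ and $0<u<1$. There are $\epsilon,\de_0>0$, depending only on $\gamma,D,u$, with the following property. If $\om$ is a $D$-perfect probability measure on $[0,1]$, if $\mu$ is $s$-Frostman with $0<s\leq n+1$, and if $0<\de\leq\de_0$, then
\[
\iint\big(|\pi_t\mu*\psi_\de(x)|-\de^{s-1-3u}\big)_+\,dx\,d\om(t)\leq\de^\epsilon.
\]
\end{proposition}

We first deduce the theorem. The upper bound for $\dim\pi_t(E)$ is trivial. Let $0<s<\dim E$. After dilating $E$, Frostman's lemma gives a non-zero $s$-Frostman measure $\mu$ on a compact subset of $E$. Fix a small $u>0$, put $f_k=\pi_t\mu*\psi_{2^{-k}}$, and let $\Phi_k(t)$ be the inner integral in Proposition \ref{prop.single} at $\de=2^{-k}$. All we shall use is that
\begin{equation}\label{eq.weak}
\int\Phi_k\,d\om\lesssim k^{-5}\qquad\text{for all large }k.
\end{equation}
By Borel--Cantelli, for $\om$-almost every $t$ we have $\Phi_k(t)\leq k^{-3}$ for all large $k$. Fix such a $t$.

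Suppose first that $s>1+3u$. Since $\pi_t\mu$ has bounded support and $\psi_\de$ decays rapidly,
\[
\|f_k\|_1\lesssim\Phi_k(t)+2^{-k(s-1-3u)}+2^{-k}.
\]
So the series $\pi_t\mu=\pi_t\mu*\varphi+\sum_{k\geq1}f_k$ converges in $L^1$, and $\pi_t(E)$ has positive measure. This deals with the case $\dim E>1$.

Suppose now that $s\leq1$, and let $0<s'<s-3u$. Let $V$ be a union of at most $2^{s'k}$ intervals of length $2^{-k}$. Convolving the indicator of the $2^{-k}$-neighbourhood of $V$ with a suitable non-negative kernel, we find $\chi\geq\mathbf 1_V$ with $\|\chi\|_\infty\lesssim1$, with $\|\chi\|_1\lesssim2^{(s'-1)k}$, and with $\widehat\chi$ supported in $[-2^k,2^k]$. Put $l=\lceil(1-s')k/2\rceil$. For large $k$,
\begin{align*}
\pi_t\mu(V)&\leq\int\chi\cdot\Big(\pi_t\mu*\varphi_{2^{-l}}+\sum_{l<i\leq k}f_i\Big)\\
&\lesssim2^l\|\chi\|_1+\sum_{i>l}\Phi_i(t)+k2^{k(1-s+3u)}\|\chi\|_1\lesssim k^{-2}.
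\end{align*}
For every $k_0$, a set of dimension less than $s'$ can be covered by such sets $V$, one for each $k\geq k_0$. It therefore has $\pi_t\mu$-measure zero. Thus $\dim\pi_t(E)\geq s'$. Letting $s'\to\dim E$ along a sequence proves the theorem.

The remaining steps prove Proposition \ref{prop.single}.

\step{Selection of constants}
Let $\tau$ be given by Theorem \ref{thm.decay}. Put $A=4n+1$ and $d=n(n+1)+1$. Choose integers $m$, and then $M$, so that
\begin{equation}\label{eq.constants}
m\tau\geq4A,\qquad uM\geq2Amd+(n+1)A.
\end{equation}
From now on implicit constants may depend on $\gamma,D,u$, and hence on $M$. Define $\De$ by $1/\De=\lceil\de^{-1/(M+A)}\rceil$, and put
\[
h_j=\De^j\quad(0\leq j\leq M),\qquad\rho=\De^M.
\]
Thus $\de\sim\rho\De^A$. We shall work with tubes of width $\rho$, which is slightly more than the wavelength $\de$.

\step{Passing from cubes to tubes}
Let $I_j(t)$ be the interval of the form $[ih_j,(i+1)h_j)$ containing $t$. We say that it has \emph{level} $j$, and we write $t_I$ for the left endpoint of an interval $I$. We construct partitions $\cP_j(t)$ of the unit ball, depending on $t$ only through $I_j(t)$, which become coarser as $j$ increases.

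For $I$ of level $j$, let $\mathcal J_I(z)=(h_j^kz^{(k)}(t_I))_{k=0}^n$. Fix a grid of cubes of side $\rho$ in $\R^{n+1}$. The cells of $\cP_0$ are the preimages of these cubes under $\mathcal J_{[0,1)}$, and we discard those of $\mu$-measure zero. Given $\cP_{j-1}(t)$, choose a point in each cell, and merge those cells whose chosen points are sent to the same cube by $\mathcal J_{I_j(t)}$. This defines $\cP_j(t)$. It has two properties.
\begin{itemize}
\item[(P1)] Every cell of $\cP_j(t)$ has diameter $O(\rho)$ in the norm $\|\cdot\|_{t,h_j}$.
\item[(P2)] For $R\geq1$, a set of diameter $O(R\rho)$ in this norm meets $O(R^{n+1})$ cells of $\cP_j(t)$.
\end{itemize}
The first follows by induction from \eqref{eq.jet2} and \eqref{eq.jet3}. The second holds because distinct cells correspond to distinct cubes, and the image of each cell lies within $O(\rho)$ of its cube.

By \eqref{eq.jet3}, a cell of $\cP_j(t)$ contains $O(\De^{-n(n+1)})$ cells of $\cP_{j-1}(t)$. The cells of $\cP_0$ have Euclidean diameter $O(\rho)$, and so have measure $O(\rho^s)$. At the other end, $\pi_t$ maps each cell of $\cP_M(t)$ into an interval of length $O(\rho)$. Conversely, by \eqref{eq.jet1} and (P2), the preimage of an interval of length $\rho$ meets $O(1)$ cells of $\cP_M(t)$.

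\step{Sorting points by where their tubes branch}
Let $P_j(z,t)$ be the cell of $\cP_j(t)$ containing $z$, and define
\[
p_j(z,t)=\frac{\mu(P_{j-1}(z,t))}{\mu(P_j(z,t))},\qquad
S(z,t)=\{1\leq j\leq M:p_j(z,t)\leq\De^u\}.
\]
Call an interval $I$ of some level \emph{bad} if $\om(I)\leq\De^{\tau/2}\om(3I)$, and let $\Theta$ be the union of the bad intervals. By bounded overlap,
\begin{equation}\label{eq.theta}
\om(\Theta)\lesssim\De^{\tau/2}.
\end{equation}

Fix $S\subset\{1,\ldots,M\}$ with $|S|\geq2Am$. If one of $I_0(t),\ldots,I_j(t)$ is bad, put $\Omega_j(t)=\emptyset$. Otherwise put
\[
\Omega_j(t)=\{z:S(z,t)\cap[1,j]=S\cap[1,j]\}.
\]
This set depends on $t$ only through $I_j(t)$. For $i<j$, it is the intersection of $\Omega_i(t)$ with a union of cells of $\cP_i(t)$.

Fix a frequency $\xi$ with $|\xi|\sim1/\de$, and consider
\[
\cE_j=\cE_j(\xi)=\int\sum_{P\in\cP_j(t)}\frac1{\mu(P)}\Big|\int_{P\cap\Omega_j(t)}e(\xi z(t))\,d\mu(z)\Big|^2\,d\om(t).
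\]
By Cauchy--Schwarz,
\begin{equation}\label{eq.monotone}
1\geq\cE_0\geq\cE_1\geq\cdots\geq\cE_M.
\end{equation}

\step{Gaining from one product with Fourier decay}
\begin{claim}\label{claim.gain}
If $j\in S$ and $j\geq2A$, then $\cE_j\lesssim\De^{\tau/2}\cE_{j-2A}+\De^{2A}$.
\end{claim}
\begin{proof}
Put $i=j-2A$ and $h=h_j$. Fix an interval $I$ of level $j$ such that neither $I$ nor any of its ancestors is bad. For $t\in I$, the partitions and sets of index at most $j$ do not depend on $t$, so we drop $t$ from their notation.

Fix $P\in\cP_j$. We may write $P\cap\Omega_j=\bigcup_\alpha(P_\alpha\cap\Omega_i)$, where the $P_\alpha$ are the cells of $\cP_i$ inside $P$ that meet $\Omega_j$. Since $j\in S$, each $P_\alpha$ lies in a cell of $\cP_{j-1}$ of measure at most $\De^u\mu(P)$. Choose $z_P\in P$ and $z_\alpha\in P_\alpha$. Write $t=t_I+hy$, and define
\[
Q_\alpha(y)=\frac1\rho\sum_{k=0}^n\frac{(z_\alpha-z_P)^{(k)}(t_I)}{k!}(hy)^k.
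\]
By (P1) we have $[Q_\alpha]\lesssim1$. By (P1) and \eqref{eq.jet1} we have $|z_\alpha-z_P|\lesssim h^{-n}\rho$. So Taylor's theorem gives
\[
z_\alpha(t)-z_P(t)=\rho Q_\alpha(y)+O(\rho h)\qquad\text{for }t\in I,
\]
where $h\leq\De^{2A}$. If $z\in P_\alpha$, then (P1) at level $i$ gives $|(z-z_\alpha)'|\lesssim\rho/h_i$ on $I$. Hence $z-z_\alpha$ varies by $O(\rho\De^{2A})$ on $I$. Now put
\[
F_\alpha(t)=\int_{P_\alpha\cap\Omega_i}e(\xi z(t))\,d\mu(z),\qquad
G_\alpha=\int_{P_\alpha\cap\Omega_i}e\big(\xi(z-z_\alpha)(t_I)\big)\,d\mu(z).
\]
With $\lambda=\xi\rho$, so that $|\lambda|\sim\De^{-A}$, we have shown that
\begin{equation}\label{eq.frozen}
F_\alpha(t)=e\big(\xi z_P(t)+\lambda Q_\alpha(y)\big)G_\alpha+O(\De^A\mu(P_\alpha))\qquad\text{for }t\in I.
\end{equation}
The important point is that $G_\alpha$ does not depend on $t$.

We next check non-concentration. Suppose that $[Q_\alpha-Q_\beta]\leq\De^n$. Then $h_{j-1}^k|(z_\alpha-z_\beta)^{(k)}(t_I)|\leq\rho$ for $1\leq k\leq n$. For $k=0$ the same quantity is $O(\rho)$, by (P1) for $P$. So $\|z_\alpha-z_\beta\|_{t_I,h_{j-1}}\lesssim\rho$. For fixed $\alpha$, property (P2) places all such $P_\beta$ in $O(1)$ cells of $\cP_{j-1}$, and their total measure is therefore $O(\De^u\mu(P))$.

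Consequently, for each $\alpha$, Theorem \ref{thm.decay} applies to $\om^I$ and to the measure giving mass $\mu(P_\beta)/\mu(P)$ to each $Q_\alpha-Q_\beta$. Write
\[
k_{\alpha\beta}=\Big|\int_Ie\big(\lambda(Q_\alpha-Q_\beta)(y)\big)\,d\om(t)\Big|.
\]
Since $I$ is not bad, we obtain
\[
\sum_\beta\frac{\mu(P_\beta)}{\mu(P)}k_{\alpha\beta}\lesssim\De^\tau\om(3I)\leq\De^{\tau/2}\om(I).
\]
As $k_{\alpha\beta}=k_{\beta\alpha}$, the inequality of arithmetic and geometric means gives
\[
\sum_{\alpha,\beta}|G_\alpha||G_\beta|k_{\alpha\beta}
\leq\sum_\alpha\frac{|G_\alpha|^2}{\mu(P_\alpha)}\sum_\beta\mu(P_\beta)k_{\alpha\beta}.
\]
Expanding the square, and using \eqref{eq.frozen} twice, we conclude that
\begin{align*}
\frac1{\mu(P)}\int_I\Big|\sum_\alpha F_\alpha\Big|^2d\om
&\lesssim\De^{\tau/2}\om(I)\sum_\alpha\frac{|G_\alpha|^2}{\mu(P_\alpha)}+\De^{2A}\mu(P)\om(I)\\
&\lesssim\De^{\tau/2}\int_I\sum_\alpha\frac{|F_\alpha|^2}{\mu(P_\alpha)}\,d\om+\De^{2A}\mu(P)\om(I).
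\end{align*}
Summing over $P$ and $I$ proves the claim.
\end{proof}

\step{Accumulating $m$ gains}
Since $|S|\geq2Am$, there are $j_1<\cdots<j_m$ in $S$ with $j_1\geq2A$ and with consecutive differences at least $2A$. Apply Claim \ref{claim.gain} at each of them, and \eqref{eq.monotone} in between. By \eqref{eq.constants},
\begin{equation}\label{eq.total}
\cE_M(\xi)\lesssim\De^{m\tau/2}+\De^{2A}\lesssim\De^{2A}\qquad\text{for all }|\xi|\sim1/\de.
\end{equation}
For $P\in\cP_M(t)$, let $g_{P,t}=\pi_t(\mu|_{P\cap\Omega_M(t)})*\psi_\de$. The projected measure lives on an interval of length $O(\rho)$, and $\int_{|x|>\rho}|\psi_\de|\lesssim\de/\rho\lesssim\De$. Hence
\[
\|g_{P,t}\|_1\lesssim\rho^{1/2}\|g_{P,t}\|_2+\De\,\mu(P).
\]
Sum over $P$ and integrate in $t$. By Cauchy--Schwarz, Plancherel and \eqref{eq.total},
\begin{align}
\int\|\pi_t(\mu|_{\Omega_M(t)})*\psi_\de\|_1\,d\om(t)
&\lesssim\Big(\rho\int\cE_M(\xi)|\widehat{\psi_\de}(\xi)|^2\,d\xi\Big)^{1/2}+\De\notag\\
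&\lesssim(\De^{-A}\De^{2A})^{1/2}+\De\lesssim\De.\label{eq.good}
\end{align}

\step{Bounding the tubes that rarely branch}
For $t\notin\Theta$, write $\mu=\mu_t^1+\mu_t^2+\mu_t^3$ as follows. The measure $\mu_t^1$ is the restriction of $\mu$ to the points with $|S(z,t)|\geq2Am$. The measure $\mu_t^2$ is its restriction to the remaining points for which some $p_j(z,t)<\De^d$. The measure $\mu_t^3$ is what is left.

Summing \eqref{eq.good} over the $O(1)$ choices of $S$ gives
\[
\int_{[0,1]\setminus\Theta}\|\pi_t\mu_t^1*\psi_\de\|_1\,d\om(t)\lesssim\De.
\]
Each cell of $\cP_j(t)$ contains $O(\De^{1-d})$ cells of $\cP_{j-1}(t)$, so $\mu_t^2$ has mass $O(\De)$. If $z$ is one of the points left for $\mu_t^3$, then \eqref{eq.constants} gives
\[
\mu(P_M(z,t))=\frac{\mu(P_0(z,t))}{\prod_{j=1}^Mp_j(z,t)}
\lesssim\rho^s\De^{-uM-2Amd}\lesssim\de^s\De^{-2uM}\lesssim\de^{s-2u}.
\]
By Step 3, every interval of length $\rho$ then has $\pi_t\mu_t^3$-measure $O(\de^{s-2u})$. Thus $|\pi_t\mu_t^3*\psi_\de|\lesssim\de^{s-1-2u}$, which is at most $\de^{s-1-3u}$ once $\de$ is small.

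For $t\in\Theta$ we use \eqref{eq.theta} and the trivial bound $\|\pi_t\mu*\psi_\de\|_1\lesssim1$. Altogether, the integral in Proposition \ref{prop.single} is $O(\De^{\tau/2})$. The proposition follows with $\epsilon=\tau/(4(M+A))$, and the proof of Theorem \ref{thm.main} is complete.

\section{Proofs of the corollaries}
\begin{proof}[Proof of Corollary \ref{cor.copies}]
Enlarging $Y$ without changing its dimension, we may assume that it is a $G_\de$ set. Suppose that $\dim Y<1$. Since $\dim Y\geq\dim K>0$, we may also suppose that $\dim X>0$.

Separating odd and even ternary digits, write $K=c+K_1+K_2$. Here $K_1,K_2\subset[0,1]$ are self-similar sets, and their natural measures $\om_1,\om_2$ are uniformly perfect. The set
\[
E=\{(x,r):r\neq0,\ x+r(K_1+K_2)\subset Y\}
\]
is $G_\de$. Its image under $(x,r)\mapsto x-cr$ contains $X$, so $\dim E\geq\dim X$. Fix $0<s<\dim X$, and let $\mu$ be a probability measure on a compact subset of $E$ with $\mu(B(z,\de))\lesssim\de^s$. On its support, $|r|\sim1$.

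Let $\mu'$ be the image of $\mu\times\om_1$ under $(x,r,k)\mapsto(x+rk,r)$, and let $E'$ be its support. With $\gamma(t)=(1,t)$, we have $\pi_t(E')\subset Y$ for all $t\in K_2$. Theorem \ref{thm.main}, applied to $\om_2$, gives $\dim Y\geq\min\{\dim E',1\}$.

It remains to bound $\dim E'$ from below. We use an $L^2$ analogue of the chain argument in \cite[Lemma 2.1]{KT} and \cite{OR}. Choose $\eta>0$ with $1-\eta>\dim Y$, and let $N\geq2$ be given by Lemma \ref{lem.sums} for $\om_1$. It does not depend on $s$. Put
\[
f(z)=\de^{-2}\mu(B(z,3\de)),\qquad Tf(x,r)=\int f(x-rk,r)\,d\om_1(k).
\]
Then $\de^{-2}\mu'(B(z,\de))\leq Tf(z)$. Also $\|f\|_1\lesssim1$ and $\|f\|_\infty\lesssim\de^{s-2}$. Lemma \ref{lem.sums} gives $\|T^Nf\|_\infty\lesssim\de^{-1-\eta}$, while $\|T^Nf\|_1\lesssim1$. Since $T$ is a Fourier multiplier in $x$, Plancherel and H\"older give
\[
\|Tf\|_2^2\leq\|f\|_2^{2(1-1/N)}\|T^Nf\|_2^{2/N}\lesssim\de^{s'-2},\qquad s'=\Big(1-\frac1N\Big)s+\frac{1-\eta}N.
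\]
Hence $(\mu'\times\mu')\{|z-z'|\leq\de\}\lesssim\de^{s'}$ for all small $\de$. So $\mu'$ has finite energy for every exponent below $s'$, and $\dim E'\geq s'$. Letting $s\to\dim X$, we obtain
\[
\dim Y\geq\Big(1-\frac1N\Big)\dim X+\frac{1-\eta}N>\Big(1-\frac1N\Big)\dim X+\frac{\dim Y}N.
\]
That is, $\dim Y>\dim X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.zero}]
For infinite $\cA\subset\N=\{1,2,\ldots\}$, let $\om_\cA$ be the law of $\sum_{a\in\cA}b_a2^{-a}$, where the $b_a$ are independent and uniform on $\{0,1\}$.

If $\cA\supset G\N$, then $\om_\cA$ is $2^{3G+3}$-perfect. Indeed, let $2^{-a-1}<r\leq2^{-a}$, with $r\leq2^{-3G-3}$. Up to endpoints, $B(x,r)$ meets at most three dyadic intervals of length $2^{-a}$, and those of positive measure all have the same measure. The ancestor $3G$ generations above such an interval has at least eight times its measure, and lies in $B(x,2^{3G+3}r)$.

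For $g\geq1$, let $\epsilon_g$ and $\de_g$ be given by Proposition \ref{prop.single} with $D=2^{3\cdot2^g+3}$ and $u=2^{-g}$. Choose integers $k_1<k_2<\cdots$ such that $2^{-k}\leq\de_g$ and $2^{-k\epsilon_g}\leq k^{-5}$ for all $k\geq k_g$. Put
\[
\cA=\bigcup_{g\geq1}\big(2^g\N\cap[1,2k_{g+1}]\big),\qquad\om=\om_\cA.
\]
Every element of $\cA$ beyond $2k_g$ is a multiple of $2^g$. So $\cA$ has density zero, and the support of $\om$ has box dimension zero.

By Step 1, it is enough to verify \eqref{eq.weak} for each fixed $u$, $s$ and $\mu$. Let $k_g\leq k<k_{g+1}$, where $2^{-g}\leq u$, and put $\cA'=\cA\cup2^g\N$. Proposition \ref{prop.single} gives $\int\Phi_k\,d\om_{\cA'}\leq k^{-5}$. The sets $\cA$ and $\cA'$ agree on $[1,2k]$, so $\om$ and $\om_{\cA'}$ can be coupled to within distance $2^{-2k}$. Moreover $\Phi_k$ is Lipschitz with constant $O(2^k)$, because $\|\psi_\de'\|_1\lesssim1/\de$. Therefore $\int\Phi_k\,d\om\leq k^{-5}+O(2^{-k})$, as required.
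\end{proof}

\end{document}
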